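# An Asymptotic Formula for the Number of Subgroups of the General Linear Group Over a Finite Field

Claude

*Autonomous unpublished manuscript*

**Abstract:** For fixed $q$, we count the subgroups of $GL_n(q)$ with relative error $O(e^{-\gamma n^3})$, and describe almost all of them. Earlier estimates concerned only the logarithm of this number [KTW]. This answers, for linear groups, the two questions that Pyber [Py] and Kantor [K] raised for permutation groups: how many subgroups there are, and whether a random one is nilpotent. Here it is nilpotent if and only if $q$ is even.

Fix $q=p^f$, and let $\mathcal G_m(x)=\sum_k\binom mk_x$. Let $\tau$ be the number of divisors of $q-1$, and $\sigma$ the number of subgroups of $\mathbb F_q^*\times\mathbb F_p^*$. For a flag in $V=\mathbb F_q^n$ with $k$ blocks, let $Q$ be its group of block unitriangular matrices. Let $T$ be the group of block scalar matrices $\mathrm{diag}(\lambda t,\lambda t^2,\dots,\lambda t^k)$, with $\lambda\in\mathbb F_q^*$ and $t\in\mathbb F_p^*$. A prime on a group denotes its derived group.

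**Theorem:** There is $\gamma=\gamma(q)>0$ such that all but a proportion $O(e^{-\gamma n^3})$ of the subgroups $H$ of $GL_n(q)$ satisfy $Q'\le H\le TQ$ for a flag with two, three or four blocks. Moreover,
$$
|\mathrm{Sub}(GL_n(q))|=\bigl(1+O(e^{-\gamma n^3})\bigr)\sum_{k=2}^4\ \sum_{n_1+\dots+n_k=n}\binom{n}{n_1,\dots,n_k}_q\Bigl[\tau\,\mathcal G_m(p)+(\sigma-\tau)\bigl(\mathcal G_{m+1}(p)-\mathcal G_m(p)\bigr)\Bigr],\tag{Count}
$$
where the $n_i$ are positive and $m=f\sum_i n_in_{i+1}$.

**Corollary:** Put $m_0=f\lfloor n^2/4\rfloor$, and let $n\to\infty$.

(a) We have
$$
|\mathrm{Sub}(GL_n(q))|\sim\binom{n}{\lfloor n/2\rfloor}_q\,\mathcal G_{\lceil n/2\rceil}(q)\cdot\begin{cases}\tau\,\mathcal G_{m_0}(2),&q\text{ even},\\ (\sigma-\tau)\,\mathcal G_{m_0+1}(p),&q\text{ odd}.\end{cases}
$$
For example, $|\mathrm{Sub}(GL_n(2))|\sim 188.18\ldots\times 2^{n^4/64+5n^2/16}$ when $4\mid n$.

(b) For even $q$, almost all subgroups are nilpotent of class two, and the proportion of $2$-groups tends to $1/\tau$. For odd $q$, almost all are non-nilpotent and solvable of derived length three.

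(c) The upper unitriangular group $U_n(q)$ has asymptotically $\frac n2\,\mathcal G_{m_0}(p)$ subgroups for even $n$, and $n\,\mathcal G_{m_0}(p)$ for odd $n$.

**Proof of the Theorem:** Roney-Dougal and Tracey [RT] proved Pyber's conjecture that $S_n$ has $2^{n^2/16+o(n^2)}$ subgroups, and disproved Kantor's conjecture that a random one is nilpotent. For simple groups of Lie type, [KTW] gives estimates on the same logarithmic scale, which in type A read $p^{(1/64+o(1))f^2n^4}$. We use neither result. We place each subgroup near an abelian section from a short list, and show that the large sections are near some $Q/Q'$ and are few. The classification of finite simple groups enters only through [AG] and [GM].

Write $G=GL_n(q)$ and $N=fn^2/4$, with $n$ large. Unmarked logarithms are to base $p$. Codimensions of additive groups of matrices are over $\mathbb F_p$. Implied constants depend only on $q$ unless stated otherwise.

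A set is *negligible* if it has at most $p^{N^2/4-\gamma n^3}$ members, for some $\gamma>0$. The additive subgroups of the $\lfloor n/2\rfloor\times\lceil n/2\rceil$ corner already give $p^{N^2/4-O(n^2)}$ subgroups of $G$, so negligible sets may be discarded.

We use three standard facts. The number $\mathcal G_m(p)$ is within constant factors of $p^{m^2/4}$. A group of order $p^k$ has at most $4(k+1)p^{k^2/4}$ subgroups (see [RT, Lemma 2.4]). A group of order $r$ has at most $r^{\log_2r}$ subgroups.

A *bounded move* replaces a subgroup of $G$ by a subgroup or an overgroup of index at most $C$. It has $|G|^{O_C(1)}$ outcomes. Indeed, an overgroup needs at most $\log_2C$ more generators, and a group with $\log_2|G|$ generators has at most $C(C!)^{\log_2|G|}$ subgroups of index at most $C$.

Say that $H$ is *$C$-close* to $A$ if $|H:H\cap A|\le C$ and $|A':A'\cap H|\le C$. Then $H$ is two bounded moves away from $(H\cap A)A'$, so
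$$
\#\{H:\ H\text{ is }C\text{-close to }A\}\le |G|^{O_C(1)}\,|\mathrm{Sub}(A/A')|.\tag{Close}
$$

The first lemma is in the spirit of the graph containers of Kleitman and Winston [KW]. It rests on two results about finite groups, in which $\Pr(X,Y)$ is the probability that random elements of $X$ and $Y$ commute.

* [BL], see also [S]: If $S\le H$ and $|S:S\cap S^x|\le r$ for all $x\in H$, then there is $K\trianglelefteq H$ with $|S:S\cap K|$ and $|K:S\cap K|$ bounded in terms of $r$.
* [DS]: If $X\le Y$ and $\Pr(X,Y)\ge1/r$, then there are $X_1\le X$ and $Y_1\trianglelefteq Y$ with $|X:X_1|$, $|Y:Y_1|$ and $|[X_1,Y_1]|$ bounded in terms of $r$.

**Lemma 1:** For every $\delta>0$ there are a constant $C$, independent of $n$, and a family of at most $|G|^{\delta\log|G|+C}$ subgroups of $G$, such that every $H\le G$ is $C$-close to a member of the family.

**Proof:** Here "bounded" means bounded in terms of $\delta$ and $p$. Fix an integer $\kappa$ with $\log\kappa\ge2/\delta$. Choose $X\subseteq H$ maximizing $|\langle X\rangle|/\kappa^{|X|}$, and put $S=\langle X\rangle$. Then $|X|\le\log|G|/\log\kappa$, and
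$$
|\langle S,Y\rangle:S|\le\kappa^{|Y|}\qquad\text{for all }Y\subseteq H.\tag{Greedy}
$$

Call $S_1\le H$ *closed* if adjoining any one element of $H$ multiplies its order by at most $\kappa^2$. Then $|S_1:S_1\cap S_1^x|\le\kappa^2$ for all $x\in H$. So [BL] gives $K(S_1)\trianglelefteq H$, meeting $S_1$ in a subgroup of index at most $C_1$ in both, where $C_1$ is a bounded integer. The group $S$ is closed. Put $K=K(S)$.

Let $Y\subseteq H$ have $t=C_1+1$ elements. Starting from $\langle S,Y\rangle$, adjoin elements that multiply the order by more than $\kappa^2$, until a closed group $S_1$ is reached. By (Greedy), at most $t$ elements are adjoined, and $|S_1:S|\le\kappa^{2t}$. Hence the normal subgroup $K(S_1)K/K$ of $H/K$ has order at most $C_2=C_1^2\kappa^{2t}$. Also, two elements of $Y$ lie in the same coset of $K(S_1)$.

Let $\Sigma$ be the set of elements of $H$ with at most $C_2$ conjugates modulo $K$. We have shown that every $t$-set contains $y\ne y'$ with $y^{-1}y'\in\Sigma$. A maximal set without such a pair has at most $C_1$ elements, and the corresponding translates of $\Sigma$ cover $H$. Therefore $\Pr(H/K,H/K)\ge1/(C_1C_2)$. By [DS], there are $K\le K_2\trianglelefteq H_1\le H$ such that $\bar H=H_1/K_2$ is abelian and $|K_2:K|$, $|H:H_1|$ are bounded.

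Start with $M=N_G(K_2)/K_2$. As long as some $x\in\bar H$ has more than $\kappa$ conjugates in $M$, replace $M$ by $C_M(x)$, which still contains $\bar H$. This stops after at most $\log|G|/\log\kappa$ steps, and then $\Pr(\bar H,M)\ge1/\kappa$. By [DS], there are $X_1\le\bar H$ and $Y_1\trianglelefteq M$, of bounded index, with $D=[X_1,Y_1]$ of bounded order.

Let $A\le G$ be the preimage of the centre of $Y_1/D$. It contains the preimage of $X_1\cap Y_1$, and $A'$ lies in the preimage of $D$. So $H$ is $C$-close to $A$ for a bounded $C$. Finally, $A$ is determined by $X$, the elements $x$, and five bounded moves, leading to $S\cap K$, $K$, $K_2$, $Y_1$ and $D$. ∎

Now let $R$ be a $p$-subgroup of $G$. A *section* is a quotient of one $R$-invariant subspace of $V$ by another. For a section $Y$, let $w(Y)$ be the largest dimension of a section of $Y$ on which $R$ acts trivially. Let $p^{\alpha(Y)}$ be the order of the abelianization of the group that $R$ induces on $Y$.

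The last assertion of the next lemma is a relative of Patterson's bound [Pa] for the number of generators of a $p$-subgroup of $GL_n(p)$. The argument resembles the maximum degree proof of Mantel's theorem on triangle-free graphs.

**Lemma 2:** Let $X$ be an invariant subspace of a section $Y$.

(i) If $R$ is trivial on $Y/X$, then $\alpha(Y)\le\alpha(X)+f\,w(X)\dim(Y/X)$. If $R$ is trivial on $X$, then $\alpha(Y)\le\alpha(Y/X)+f\,w(Y/X)\dim X$.

(ii) For every section $Z$ of $Y$, we have $\alpha(Y)\le\alpha(Z)+f\,w(Y)(\dim Y-\dim Z)$.

In particular, $\alpha(Y)\le f\,w(Y)(\dim Y-w(Y))$, and $|R/R'|\le p^N$.

**Proof:** Intersecting a trivial section with a submodule, and projecting it to the quotient, shows that $w$ is subadditive on extensions.

Suppose $R$ is trivial on $Y/X$, and put $t=\dim Y/X$. In the group induced on $Y$, the kernel $K$ of the action on $X$ is an $\mathbb F_pR$-submodule of $\mathrm{Hom}(Y/X,X)\cong X^t$. After extending scalars from $\mathbb F_p$ to $\mathbb F_q$, the module $X^t$ becomes a sum of $ft$ Galois twists of $X$. So $\log|K/[K,R]|\le ft\,w(X)$. This gives the first half of (i), and the second half is dual.

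For (ii), grow $Z$ into $Y$ by adding one column or one row at a time, and use (i). The last assertions follow by taking $Z$ trivial of dimension $w(Y)$. ∎

**Lemma 3:** Let $L$ and $M$ be additive groups of $r\times s$ and $s\times t$ matrices over $\mathbb F_q$. The additive group $LM$ generated by their products satisfies
$$
\operatorname{codim}LM\le\frac{10ft}{s}\operatorname{codim}L+\frac{10r}{9s}\operatorname{codim}M.
$$

**Proof:** Read the positions of a matrix row by row from the top, each row from right to left. Let $L_{ij}\le\mathbb F_q$ consist of the $(i,j)$ entries of those members of $L$ whose earlier entries vanish. Then $|L|=\prod|L_{ij}|$ and $(LM)_{ij}\supseteq L_{ik}M_{kj}$.

At most $(10/s)\operatorname{codim}L$ rows of $L$ have more than $s/10$ positions with $L_{ik}\neq\mathbb F_q$. At most $(10/(9fs))\operatorname{codim}M$ columns of $M$ have at least $9s/10$ positions with $M_{kj}=0$. For any other row $i$ and column $j$, some $k$ has $L_{ik}=\mathbb F_q$ and $M_{kj}\ne0$, so $(LM)_{ij}=\mathbb F_q$. An excluded row costs at most $ft$, and an excluded column at most $fr$. ∎

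Call a flag *good* if its block sizes are $(a,b,c,d)$ with $b,c\ge n/5$, where $a$ or $d$ may be $0$. Write $Q=1+J$, so that $Q'=1+J^2$ and $J^4=0$. Then $Q/Q'$ is the space of triples $x=(x_1,x_2,x_3)$ of $a\times b$, $b\times c$ and $c\times d$ matrices. Its dimension over $\mathbb F_p$ is
$$
m=f\bigl((a+c)(b+d)-ad\bigr)\le N-fad.
$$
Modulo $1+J^3$, the commutator of elements with images $x$ and $y$ is
$$
(x_1y_2-y_1x_2,\ x_2y_3-y_2x_3).\tag{Bracket}
$$

From now on $\varepsilon>0$ is a sufficiently small constant depending on $q$. The implied constants in Lemmas 4 and 6 do not depend on it.

**Lemma 4:** Let $1\le\Delta\le\varepsilon n^2$, and let $R\le G$ be a $p$-group with $|R/R'|\ge p^{N-\Delta}$. Then there is a good flag, invariant under $N_G(R)$, for which $N-m=O(\Delta)$ and
$$
|R:R\cap Q|,\quad|Q:R\cap Q|,\quad|Q':(R\cap Q)'|\ \le\ p^{O(\Delta)}.
$$

**Proof:** *Step 1: five blocks.* On the invariant subspaces $X$ of a section $Y$, the function $\dim X-\dim[X,R]$ is supermodular. So it has a largest maximizer $X$, and $X/[X,R]$ is a canonical trivial section of dimension $w(Y)$.

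For $Y=V$, call this section $V_2/V_1$. Passing to the dual space if necessary, assume that $\dim V_1\le\dim V/V_2$. For $Y=V/V_2$, call it $V_4/V_3$. The chain $0\subseteq V_1\subseteq V_2\subseteq V_3\subseteq V_4\subseteq V$ is invariant under $N_G(R)$. Let its factors have dimensions $a,b,e,c,d$, and put $s=e+d$. Thus $b=w(V)\ge c=w(V/V_2)$.

Lemma 2 gives $fb(n-b)\ge N-\Delta$, so $|b-n/2|\le\sqrt\Delta$. Hence $a\le0.6\,b$ and $b-a\ge n/5$. Since $N\ge fb(n-b)$, Lemma 2(ii) also gives, for every section $Y$,
$$
\alpha(Y)\ge fb(\dim Y-b)-\Delta.\tag{Slack}
$$

Put $a'=w(V_1)$. By (Slack) and Lemma 2,
$$
fab-\Delta\le\alpha(V_2)\le fa'(a-a')+fa'b.
$$
So $(a-a')(b-a')\le\Delta$, and $a-a'=O(\Delta/n)$. The group induced on $V_1$ is unitriangular and trivial on a section of dimension $a'$. Its order is therefore at most $q^{a(a-a')}=p^{O(\Delta)}$.

Similarly $fb(c+s)-\Delta\le\alpha(V/V_1)\le\alpha(V/V_2)+fbc$, whence
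$$
fbs-\Delta\le\alpha(V/V_2)\le fcs.\tag{Top}
$$
So $s(b-c)\le\Delta$. But $b-c=2b-n+a+s\ge a+s-2\sqrt\Delta$. It follows that
$$
s\le3\sqrt\Delta,\qquad as\le7\Delta,\qquad c\ge n/5.
$$
The groups induced on the blocks of sizes $e$ and $d$ have order at most $q^{s^2}$. So the subgroup $R_1$ acting trivially on all five blocks has index $p^{O(\Delta)}$ in $R$. Passing to a subgroup of such an index lowers each $\alpha$ by at most $O(\Delta)$.

*Step 2: $e=O(\Delta/n)$.* Assume $e>0$, and consider the group that $R_1$ induces on $V_4/V_1$. Its elements have a $b\times e$ block $x$, an $e\times c$ block $y$, and a $b\times c$ corner.

The $x$'s form a group of codimension $O(\Delta)$, by (Slack) for $V_3/V_1$. So do the $y$'s, since (Top) and Lemma 2(ii) give $\alpha(V_4/V_2)\ge fce-\Delta$. By (Slack) for $V_4/V_1$, the derived group has order at most $p^{fec+O(\Delta)}=p^{O(n\sqrt\Delta)}$.

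Put $u=\lfloor n/(100f)\rfloor$. Let $L$ consist of the $x$'s of those elements whose $y$ vanishes in its first $u$ columns. Let $M$ consist of the first $u$ columns of all the $y$'s. Then $\operatorname{codim}L\le feu+O(\Delta)$ and $\operatorname{codim}M=O(\Delta)$. The corner of a commutator is $xy'-x'y$, so the derived group has order at least $|LM|$. By Lemma 3,
$$
O(n\sqrt\Delta)\ge\log|LM|\ge fbu-10f^2u^2-O(\Delta n/e)\ge n^2/1000-O(\Delta n/e).
$$
Since $\varepsilon$ is small, $e=O(\Delta/n)$.

*Step 3: four blocks.* Drop $V_3$ from the chain, and rename $c+e$ as $c$. This gives a good flag with block sizes $(a,b,c,d)$. By Step 2, $R_0=R\cap Q$ has index $p^{O(\Delta)}$ in $R$.

Let $E$ be the image of $R_0$ in $Q/Q'$, and $\theta$ its codimension. Its projections $E_1$ and $E_3$ to the first and third components have codimension $O(\Delta)$. For $E_1$ this is (Slack) for $V_2$. For $E_3$ it follows from (Top) and $ed\le9\Delta$.

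Let $Z$ be the group generated by the pairs (Bracket) with $x,y\in E$, and $\zeta$ its codimension. Then $\log|Q':R_0'|\le\zeta+fad=\zeta+O(\Delta)$. Since $\log|R_0/R_0'|\ge N-O(\Delta)$, we get
$$
\theta+(N-m)\le\zeta+O(\Delta).
$$
The lemma therefore follows once we show that
$$
\zeta\le\tfrac23\,\theta+O(\Delta).\tag{Shrink}
$$

*Step 4: proof of (Shrink).* Let $M=\{y:(0,y,0)\in E\}$, which has codimension at most $\theta$. The group $Z$ contains $(x_1y,-yx_3)$ for all $x\in E$ and $y\in M$. Let $\beta>0$ be a small constant, chosen before $\varepsilon$.

If $a>\beta^2n$, then $d=O(\Delta/n)$. By Lemma 3 and $a\le0.6\,b$,
$$
\zeta\le fbd+\operatorname{codim}E_1M\le\tfrac23\,\theta+O(\Delta).
$$

If $a\le\beta^2n$, put $u=\lceil\beta n\rceil$. Let $M^*$ consist of the members of $M$ supported on the first $u$ rows, regarded as $u\times c$ matrices. Let $E_1^*$ consist of the first $u$ columns of the members of $E_1$. Let $E_3^*=\{x_3:x\in E,\ x_1=0\}$. Both $M^*$ and $E_3^*$ have codimension at most $\theta$.

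Filter $Z$ by looking first at the last $b-u$ rows of its second component, then at its first component, and then at the remaining $u$ rows. This gives
$$
\zeta\le\operatorname{codim}ME_3+\operatorname{codim}E_1^*M^*+\operatorname{codim}M^*E_3^*.
$$
By Lemma 3, the right side is
$$
O\bigl(\theta\,(d/n+a/u+u/n)+\Delta n/u\bigr)=O\bigl(\theta(\sqrt\varepsilon+\beta)+\Delta/\beta\bigr).
$$
This proves (Shrink) when $\beta$ and $\varepsilon$ are small. ∎

**Lemma 5:** Let $g$ preserve a good flag, and act as $g_i$ on its blocks. Suppose that $g-1$ has $\mathbb F_p$-rank $\rho$ on $Q/Q'$. Then $\sum_i\operatorname{rank}(g_i-\lambda)\le100\rho/n$ for some $\lambda\in\mathbb F_q$.

**Proof:** We may assume $\rho<n^2/100$. Over the algebraic closure, let $b_{\lambda j}$ and $c_{\lambda j}$ count the Jordan blocks of $g_2$ and $g_3$ with eigenvalue $\lambda$ and size at least $j$. These numbers add up to $b$ and $c$ respectively. The solutions of $g_2x=xg_3$ form a space of dimension $\sum b_{\lambda j}c_{\lambda j}$, which is at least $bc-\rho$.

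Choose $\lambda$ with $b_{\lambda1}$ largest. Then $bc-\rho\le b_{\lambda1}c$, so $b-b_{\lambda1}\le\rho/c$. Also $bc-\rho\le b\,c_{\lambda1}+(b-b_{\lambda1})c$, so $c-c_{\lambda1}\le2\rho/b$. Thus the $\lambda$-eigenspaces fill more than half of both blocks, and in particular $\lambda\in\mathbb F_q$.

Restricting $g_1x-xg_2$ to the $\lambda$-eigenspace of $g_2$ gives $\rho\ge\frac b2\operatorname{rank}(g_1-\lambda)$. In the same way, $\rho\ge\frac c2\operatorname{rank}(g_4-\lambda)$. ∎

We now pass to arbitrary subgroups, using three more published results.

* [AG]: A subgroup $X$ of $GL_n(q)$ with $O_p(X)=1$ has $|X/X'|<q^n$.
* [GM]: If a finite group has no trivial composition factor on a module $Y$, then some element $g$ has $\operatorname{rank}(g-1)\ge\frac12\dim Y$.
* [CD]: A finite group with an abelian subgroup of index $I$ has a characteristic abelian subgroup of index at most $I^2$.

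For $A\le G$, put $R=O_p(A)$, and define $\Delta=\Delta(A)$ by
$$
|RA'/A'|=p^{N+1-\Delta}.
$$
By Lemma 2, $\Delta\ge1$. The group $A/R$ acts faithfully on the sum of the composition factors of $V$, so [AG] gives $|A/RA'|\le q^n$. Call $A$ *saturated* if $A/A'$ is a maximal abelian subgroup of $N_G(A')/A'$.

**Lemma 6:** If $\Delta=\Delta(A)\le\varepsilon n^2$, then $|A/R|\le p^{O(1+\Delta^2/n^2)}$, and there is a good flag with
$$
|A:A\cap Q|,\quad|Q':Q'\cap A'|\ \le\ p^{O(\Delta)}.
$$
The number of saturated $A$ with a given such $\Delta$ is at most $p^{O(n^2+n\Delta^{3/2})}$.

**Proof:** Take the flag that Lemma 4 gives for $R$. It is $A$-invariant. The group $R\cap A'$ has order $|R|\,p^{\Delta-N-1}\le|Q'|\,p^{O(\Delta)}$, and it contains $(R\cap Q)'$, which has index $p^{O(\Delta)}$ in $Q'$. So its image modulo $Q'$ has order $p^{O(\Delta)}$.

For $g\in A$, the map $g-1$ on $Q/Q'$ sends the image of $R\cap Q$ into the image of $R\cap A'$. Hence $g-1$ has rank $O(\Delta)$ on $Q/Q'$. By Lemma 5, there are $r=O(\Delta/n)$ and scalars $\lambda(g)$ with
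$$
\sum_i\operatorname{rank}(g_i-\lambda(g))\le r.
$$
Since $3r<n$, the scalar $\lambda(g)$ is unique and $\lambda$ is a homomorphism. By [GM], the nontrivial composition factors of $\ker\lambda$ on $V$ have total dimension at most $2r$. The kernel of its action on them is $O_p(\ker\lambda)\le R$. So $|A/R|\le q^{1+4r^2}$.

This proves the first assertion, and also shows that $|A':A'\cap Q'|\le p^{O(\Delta)}$. For the count, we choose the flag, in $p^{O(n^2)}$ ways, and then four groups in turn.

*The group $\Omega=AQ$.* The group $\Lambda=\Omega/Q$ has order $p^{O(\Delta)}$, so it has $O(\Delta)$ generators. Each is a block diagonal matrix within rank $r$ of a scalar. There are at most $q^{1+2nr}=p^{O(\Delta)}$ such matrices, so $\Omega$ has $p^{O(\Delta^2)}$ possibilities.

*The group $A'\cap Q'$.* It is cut out of $Q'\cong J^2$ by $O(\Delta)$ linear functionals over $\mathbb F_p$. Since $fad\le N-m=O(\Delta)$, we may assume by symmetry that $d=O(\sqrt\Delta)$. So a functional has $p^{O(n\sqrt\Delta)}$ possibilities on the last block column.

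On the $a\times c$ block, a functional is $z\mapsto\mathrm{Tr}_{\mathbb F_q/\mathbb F_p}\operatorname{tr}(\varphi z)$ for a matrix $\varphi$. Composed with $x_1y_2-y_1x_2$, it gives an alternating form of rank $2fb\operatorname{rank}\varphi$ on the pairs $(x_1,x_2)$. The elements of $R\cap Q$ whose last block column agrees with that of the identity give an isotropic subspace of codimension $O(\Delta)$. So $\operatorname{rank}\varphi=O(\Delta/n)$. Altogether, $A'\cap Q'$ has $p^{O(n\Delta^{3/2})}$ possibilities.

*The group $A'$.* It is generated by $A'\cap Q'$ and $O(\Delta)$ commutators of elements of $\Omega$. In $\Omega/Q'=\Lambda\ltimes Q/Q'$, the commutator of elements lying over $l$ and $l'$ is $[l,l']$ times an element of $(l-1)(Q/Q')+(l'-1)(Q/Q')$. So the commutators fall into $p^{O(\Delta)}$ cosets of $Q'$, and hence into $p^{O(\Delta)}$ cosets of $A'\cap Q'$. This gives $p^{O(\Delta^2)}$ possibilities.

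*The group $A$.* The group $\bar A=A/A'$ is maximal abelian in $N_\Omega(A')/A'$, with index $p^{O(\Delta)}$. By [CD], the latter group has a normal abelian subgroup $K$ of index $p^{O(\Delta)}$, which we fix. There are $p^{O(\Delta^2)}$ possibilities for $\bar AK$.

By maximality, $\bar A\cap K=C_K(\bar AK)$. This is a normal subgroup of $\bar AK$, of index $p^{O(\Delta)}$, and it is determined by $\bar AK$. So there remain $p^{O(\Delta^2)}$ possibilities for $\bar A$. ∎

Fix a good flag. For a subspace $E$ of $Q/Q'$ over $\mathbb F_p$, let $P_E$ be its preimage in $Q$. Call $E$ *generic* if the following hold.

1. The pairs (Bracket), with $x,y\in E$, generate $Q'/(1+J^3)$.
2. The last components of the members of $E$ (namely $x_3$, or $x_2$ if $d=0$) have no common nonzero kernel vector.
3. Every element of $G$ that preserves both the flag and $E$ lies in $TQ$.

**Lemma 7:** The pairs consisting of a good flag and a non-generic $E$ form a negligible set. If $E$ is generic, then $P_E'=Q'$, and $P_E$ is the only subgroup of $Q$ with image $E$. Moreover, $P_E$ determines the flag, among all good flags with generic subspaces.

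**Proof:** Note that $n^2/25\le m\le N$, and that factors $p^{O(n^2)}$ do not affect negligibility.

If condition 1 fails, then some nonzero functional turns (Bracket) into an alternating form for which $E$ is isotropic. The form has rank $2\rho$, with $n/5\le\rho\le m/2$. It has $\prod_{i=1}^\rho(p^i+1)$ maximal isotropic subspaces, each of dimension $m-\rho$. So the number of such $E$ is at most $p$ to the power
$$
\rho^2/2+(m-\rho)^2/4+O(n^2)\le m^2/4-m\rho/8+O(n^2).
$$

If condition 2 fails, then $E$ lies in one of at most $q^n$ subspaces of codimension at least $n/5$.

If condition 3 fails, then $E$ is invariant under some $g\notin TQ$ preserving the flag. The group $T$ induces every scalar of $\mathbb F_p^*$ on $Q/Q'$. So by Lemma 5, each eigenspace of $g$ on $Q/Q'$ has codimension at least $n/100$.

For an irreducible polynomial $\phi$ over $\mathbb F_p$, let $l_j$ count the elementary divisors $\phi^i$ of $g$ on $Q/Q'$ with $i\ge j$, and put $z=p^{\deg\phi}$. Birkhoff's formula [B] says that the $\phi$-primary part has
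$$
\prod_jz^{k_{j+1}(l_j-k_j)}\binom{l_j-k_{j+1}}{k_j-k_{j+1}}_z\le\prod_{j:\,l_j>0}4z^{l_j^2/4}
$$
invariant subspaces with corresponding numbers $k_j$. Over all $\phi$ and $j$, the numbers $l_j\deg\phi$ add up to $m$. Each $l_j$ is at most $\max(m-n/100,\,m/2)$. So $g$ has at most $8^mp^{m(m-n/100)/4}$ invariant subspaces. This proves the first assertion.

Let $P\le Q$ have generic image $E$. By condition 1, $P'(1+J^3)=Q'$. Hence $[P',P]$ contains $1+yx_3$ for every $a\times c$ matrix $y$ and every $x\in E$. By condition 2, these elements generate $1+J^3$. So $P'=Q'$ and $P=P_E$.

If the flag has two blocks, then $Q'=1$, and condition 2 shows that the first block is the fixed space of $P_E$. Otherwise $Q'=1+J^2\ne1$ determines the flag. Its members are the subspaces $W=J^2v$, for $v\in V$, together with the subspaces $\{v':J^2v'\subseteq W\}$. ∎

We can now finish the proof of the theorem. Fix $\varepsilon$, and apply Lemma 1 with $\delta=\varepsilon/(64f)$. This fixes $C$. The $p'$-part of any $A/A'$ has order at most $q^n$, so it has $p^{O(n^2)}$ subgroups.

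Consider first those $H$ that are $C$-close only to groups with $|A/A'|<p^{N-\varepsilon n^2/2}$. By Lemma 1 and (Close), their number is at most $p$ to the power
$$
\delta f^2n^4+\tfrac14(N-\varepsilon n^2/2)^2+O(n^2)\le N^2/4-\varepsilon fn^4/64+O(n^2).
$$
They are negligible.

For every other $H$, choose $A$ with $|A/A'|$ as large as possible, subject to $H$ being $C$-close to $A$. Then $\Delta=\Delta(A)\le\varepsilon n^2/2+fn+1\le\varepsilon n^2$. Also $A$ is saturated: if $A_1/A'$ were a larger abelian subgroup of $N_G(A')/A'$, then $H$ would be $C$-close to $A_1$ too.

By Lemma 6, $\log|A/A'|\le N-\Delta/2+O(1)$. So by Lemma 6 and (Close), the number of $H$ with a given $\Delta$ is at most $p$ to the power
$$
O(n\Delta^{3/2})+\tfrac14(N-\Delta/2)^2+O(n^2)\le N^2/4-N\Delta/6+O(n^2).
$$
Here the constant in $O(n\Delta^{3/2})$ does not depend on $\varepsilon$, and we used that $\varepsilon$ is small. Thus the $H$ with $\Delta$ at least any fixed positive multiple of $n$ are negligible. By Lemma 6 again, for each fixed $\eta>0$, all but negligibly many $H$ admit a good flag with
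$$
|H:H\cap Q|\le p^{\eta n},\qquad|Q':Q'\cap H|\le p^{\eta n}.
$$

For such an $H$, and $g\in H$, put $P(g)=H\cap Q\cap gQg^{-1}$, and let $E$ be its image in $Q/Q'$. Then $P(g)$ has index at most $p^{2\eta n}$ in $H$, and at most $p^{3\eta n}$ in $P_E$. So $H$ is obtained from $P_E$ by $O(\eta n)$ steps to a maximal subgroup of a $p$-group, followed by adjoining $O(\eta n)$ elements. This can be done in $p^{O(\eta n^3)}$ ways. Take $\eta$ small compared with the constant $\gamma$ of Lemma 7. Then the $H$ for which some $P(g)$ has non-generic image are negligible.

For the remaining $H$, every $P(g)$ is of the form $P_E$ with $E$ generic. Since $P(g)=gP(g^{-1})g^{-1}$, it is also of this form for the flag translated by $g$. By Lemma 7, $g$ preserves the flag. Hence $g$ normalizes $P(1)=H\cap Q$, and condition 3 gives $g\in TQ$. Thus $Q'\le H\le TQ$, and $H\cap Q$ has generic image.

It remains to count. Fix a good flag, a subspace $E$, and a subgroup $K\le T$. The groups $H$ with $H\cap Q=P_E$ and $HQ=KQ$ correspond to the complements of $Q/P_E$ in $KQ/P_E$. These are all conjugate, since $p\nmid|K|$.

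If $K$ is one of the $\tau$ groups of scalar matrices, there is one complement. Otherwise $K$ acts on $Q/P_E$ through a nontrivial character with values in $\mathbb F_p^*$, and there are $|Q/P_E|$ complements. By the $q$-Pascal rule,
$$
\sum_E|Q/P_E|=\sum_k\binom mk_pp^k=\mathcal G_{m+1}(p)-\mathcal G_m(p).
$$
So the square bracket in (Count) is the number of $H$ between $Q'$ and $TQ$.

By Lemma 7, non-generic $E$ contribute negligibly. When $E$ is generic, $O_p(H)=P_E$ determines the flag, so no such $H$ is counted twice.

Finally, the flags that are not good contribute negligibly to (Count), because they have $m\le N-n/10$. Indeed, suppose $m>N-n/10$. With two blocks, both have size $n/2+O(\sqrt n)$. With three, the middle one does, and one of its neighbours has size at least $n/5$. With four, $n_1n_4<n/10$ and $n_1+n_3=n/2+O(\sqrt n)$, so $n_2,n_3\ge n/5$. In each case the flag is good. ∎

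**Proof of the Corollary:** The largest value of $m$ is $m_0$. It is attained by the two-block types with sizes $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$, and by the three-block types whose middle block has one of these sizes. There are $n/2$ such types for even $n$, and $n$ for odd $n$. Their multinomial coefficients add up to
$$
\binom{2h}{h}_q\bigl(\mathcal G_h(q)-1\bigr)\quad(n=2h),\qquad\binom{2h+1}{h}_q\bigl(\mathcal G_h(q)+\mathcal G_{h+1}(q)-2\bigr)\quad(n=2h+1).
$$
In both cases this is $q^{5n^2/16+O(n)}$.

Any other type has $m\le m_0-f$, which divides the square bracket in (Count) by at least $q^{n^2/8-O(1)}$. Its multinomial coefficient is $O(q^{3n^2/8})$. Since $3/8-1/8<5/16$, these types do not affect the leading term. Also $\sigma=\tau$ exactly when $p=2$. This proves (a). The numerical constant comes from
$$
\mathcal G_m(x)\sim x^{m^2/4}\sum_{j\in m/2+\mathbb Z}x^{-j^2}\prod_{i\ge1}(1-x^{-i})^{-1}.
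$$

The same computation shows that almost all $H$ have three blocks, so that $P_E$ has class exactly two. If $p=2$, then $H=K\times P_E$, and the $\tau$ choices of $K$ are equally frequent. If $p$ is odd, then $K$ is almost always non-scalar. In that case $[E,K]=E$, so $H$ is not nilpotent, $H'=P_E$ and $H''=Q'$. This proves (b).

All but negligibly many subgroups of $U=U_n(q)$ are groups $P_E$ with $E$ generic. A flag in a Schubert cell of dimension $\ell$ has $|Q:Q\cap U|=q^\ell$, and there are at most $(nq)^\ell$ such flags of each type. If $P_E\le U$, then $Q'\le U$, and $E$ lies in a fixed subspace of codimension $f\ell$. So such a flag accounts for at most
$$
\mathcal G_{m-f\ell}(p)=O\bigl(q^{-\ell m_0/4}\,\mathcal G_{m_0}(p)\bigr)
$$
subgroups. Thus only the standard flags, those with $\ell=0$, affect the leading term, and among them only those with $m=m_0$. This proves (c). ∎

The theorem also covers $SL_n(q)$, $PGL_n(q)$ and the simple groups $PSL_n(q)$. Let $SL_n(q)\le G_1\le GL_n(q)$, and let $Z\le G_1$ be a group of scalars. The subgroups of $G_1/Z$ correspond to the $H$ with $Z\le H\le G_1$. So (Count) holds for $G_1/Z$ once, for each flag, $\sigma$ counts the groups $K$ with $Z\le K\le T\cap G_1$, and $\tau$ counts the scalar ones among them.
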